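\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bH}{\mathbb H}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}

\title{Geodesic Restrictions of Hecke--Maass Forms via the Microlocal Lift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Marshall's bound for the $L^2$ norm of a Hecke--Maass form along a geodesic segment on a compact arithmetic hyperbolic surface. The proof uses no spherical functions or oscillatory integrals, and it lowers the exponent from $3/14$ to $1/12$.
\end{abstract}

\maketitle

\section{Introduction}

One measure of the concentration of a Laplace eigenfunction on a compact surface is the size of its restriction to a geodesic. If $\Delta \psi = (1/4+t^2)\psi$ with $t \ge 2$ and $\|\psi\|_2 = 1$, Burq, G\'erard and Tzvetkov \cite{BGT} showed that
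\[
\| \psi|_\ell \|_2 \ll t^{1/4}
\]
for every geodesic segment $\ell$ of unit length (see also Reznikov \cite{Re} for hyperbolic surfaces). The exponent is attained on the round sphere.

Suppose now that the surface $X$ comes from a maximal or Eichler order in a quaternion division algebra over $\Q$, and that $\psi$ is also a Hecke eigenfunction. Using the amplification method of Iwaniec and Sarnak \cite{IS}, Marshall \cite[Theorem 1.1]{M} proved that $\| \psi|_\ell \|_2 \ll_\epsilon t^{3/14+\epsilon}$, uniformly in $\ell$. We shall give a simpler proof of his theorem, in the following stronger form.

\begin{theorem}
\label{main}
If $\psi$ is an $L^2$-normalised Hecke--Maass form on $X$ with spectral parameter $t \ge 2$, then
\[
\| \psi|_\ell \|_2 \ll_\epsilon t^{1/12 + \epsilon}
\]
uniformly over all geodesic segments $\ell$ of unit length.
\end{theorem}

The condition $t \ge 2$ is harmless, since the forms it excludes span a finite-dimensional space. The Kakeya--Nikodym inequality of Blair and Sogge \cite{BS} turns Theorem \ref{main} into an $L^4$ bound.

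\begin{cor}
\label{L4}
Under the same hypotheses, $\| \psi \|_4 \ll_\epsilon t^{1/24 + \epsilon}$.
\end{cor}

We know of two earlier routes to Marshall's theorem. His own starts from a spectral projector built with the Harish-Chandra transform, and splits $\psi|_\ell$ according to frequency. Frequencies far from $\pm t$ are treated with asymptotics for the spherical function. Those near $\pm t$ require a chain of oscillatory integral estimates, together with a count of Hecke returns that uses ideals in real quadratic fields. The work of Hou and Huang on weighted restrictions \cite{HH1} and microlocal Kakeya--Nikodym norms \cite{HH2} builds on this analysis. The second route is through the bound $\|\psi\|_4 \ll_\epsilon t^{3/152+\epsilon}$, which Humphries and Khan \cite{HK} derive from the triple product formula and moments of $L$-functions. Their bound is stronger than Corollary \ref{L4}, and by Bourgain's inequality $\|\psi|_\ell\|_2 \ll t^{1/8} \|\psi\|_4$ \cite{Bo} it gives the restriction exponent $11/76$.

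Our proof takes place on the unit tangent bundle of $X$, and has three steps.

\begin{enumerate}
\item Every $L^2$-normalised Hecke eigenfunction on the unit tangent bundle has mass $\ll_\epsilon \kappa^{2/3-\epsilon}$ in a tube of radius $\kappa$ about a geodesic segment (Proposition \ref{tube}). The Laplacian plays no part here, and the counting uses only the trivial bound for lattice points in a cylinder and the divisor bound.

\item The mass of $\psi$ on $\ell$ is bounded by the mass of its microlocal lift $\Psi$ on the unit vectors based along a slightly longer segment (Proposition \ref{lift}). This takes one integration by parts and a telescoping sum.

\item Under the geodesic flow, the vectors that make an angle of about $\kappa$ with the segment sweep out part of a tube of radius $\kappa$. As $|\Psi|$ varies slowly along the flow, the first step bounds their contribution by $\kappa^{-1} \kappa^{2/3-\epsilon}$. Only angles $\kappa \gg t^{-1/2}$ matter (Proposition \ref{flow}).
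\end{enumerate}

Several ingredients are borrowed. Tube estimates for Hecke eigenfunctions originate with Bourgain and Lindenstrauss \cite{BL} and were developed by Silberman and Venkatesh \cite{SV}; a microlocal version with $1/4$ in place of $2/3$ is in \cite{HH2}. The amplifier is that of \cite{IS}. The idea of summing the matrix count over the determinant, and of detecting square determinants by factoring a difference of squares, is taken from the work of Harcos and Templier on sup norms in the level aspect \cite{HT}. The microlocal lift is due to Zelditch \cite{Z}, and we use a smoothed version of the form given to it by Wolpert \cite{W} and Lindenstrauss \cite{L}. What we believe to be new is the reduction in steps (2) and (3), and the use of the Harcos--Templier count for tubes.

Marshall also obtains a conditional bound. Suppose that the normalised Hecke eigenvalues $\lambda(p)$ at primes satisfy
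\begin{equation}
\label{thick}
\sum_{L \le p \le 2L} |\lambda(p)| \gg_\epsilon L^{1-\epsilon} \qquad (L \ge 2).
\end{equation}
He shows that (\ref{thick}) and the Ramanujan conjecture together give the exponent $1/8$. Changing one parameter in our argument gives the following.

\begin{theorem}
\label{conditional}
If (\ref{thick}) holds, then $\| \psi|_\ell \|_2 \ll_\epsilon t^\epsilon$ uniformly in $\ell$.
\end{theorem}

Theorem \ref{main} is proved in Sections \ref{amp} and \ref{L2}. None of the estimates quoted above is used there.

\section{Notation}
\label{notation}

Let $D$ be an indefinite quaternion division algebra over $\Q$, and let $R \subset D$ be a maximal or Eichler order. We identify $D \otimes \R$ with $M_2(\R)$. Then $R$ is a lattice in $M_2(\R)$ on which $\tr$ and $\det$ take integer values, and $\det \alpha \neq 0$ for all nonzero $\alpha \in R$. Put $R(n) = \{ \alpha \in R : \det \alpha = n \}$. The group $\Gamma = R(1)$ is a cocompact lattice in $G = SL_2(\R)$ containing $-1$, and $X = \Gamma \backslash \bH$. We pull functions back from $X$ to $\Gamma \backslash G$ by $g \mapsto gi$, and scale Haar measure so that this preserves $L^2$ norms.

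The normalised Hecke operators on $L^2(\Gamma \backslash G)$ are
\[
T_n f(g) = n^{-1/2} \sum_{\alpha \in \Gamma \backslash R(n)} f( n^{-1/2} \alpha g).
\]
They commute with right translations. We use the standard fact (see \cite{E, IS}) that, for some integer $q \ge 1$ depending on $R$, those with $(n,q) = 1$ are self-adjoint and satisfy
\begin{equation}
\label{Heckerel}
T_m T_n = \sum_{d | (m,n)} T_{mn/d^2}.
\end{equation}
Our form $\psi$ satisfies $\|\psi\|_2 = 1$, $\Delta \psi = (1/4+t^2) \psi$, and $T_n \psi = \lambda(n) \psi$ for $(n,q) = 1$. We set
\[
V = \{ v \in C^\infty(\Gamma \backslash G) : T_n v = \lambda(n) v \text{ whenever } (n,q) = 1 \}.
\]

The matrices
\[
H = \frac12 \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \qquad
P = \frac12 \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \qquad
W = \frac12 \begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}
\]
satisfy $[H,P] = W$, $[H,W] = P$ and $[W,P] = H$. They act on $V$ by differentiation on the right, as skew-symmetric operators. The Casimir operator $C = H^2 + P^2 - W^2$ commutes with them, and equals $-\Delta$ on functions pulled back from $X$. We write $a(x) = \exp(xH)$ and $k(\theta) = \exp(\theta W)$. Every unit geodesic segment has an arc length parametrisation $x \mapsto g a(x) i$, $0 \le x \le 1$, with $g \in G$.

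Implied constants depend only on $R$, on $\epsilon$ where it appears, and in Theorem \ref{conditional} on the constants in (\ref{thick}). The letter $p$ denotes a prime.

\section{Amplification on tubes}
\label{amp}

For $0 < \kappa \le 1$, define the tube
\[
B_\kappa = \{ h \in G : |h_{11}|, |h_{22}| \le 5, \ |h_{12}|, |h_{21}| \le 5\kappa \}.
\]
The Hecke operators enter the proof only through the following estimate.

\begin{prop}
\label{tube}
For all $v \in V$, $g \in G$ and $0 < \kappa \le 1$, we have
\[
\int_{g B_\kappa} |v(h)|^2 dh \ll_\epsilon \kappa^{2/3 - \epsilon} \| v \|_2^2.
\]
\end{prop}

Multiplying $g$ on the left by an element of $\Gamma$, we may take it to lie in a fixed compact set. Let $M(n)$ be the number of $\alpha \in R(n)$ for which $n^{-1/2} \alpha g B_\kappa$ meets $g B_\kappa$.

\begin{lemma}
\label{count}
For $Y \ge 1$, we have
\[
\sum_{n \le Y^2} M(n) \ll Y^2 (1 + \kappa Y)^2 \qquad \text{and} \qquad \sum_{m \le Y} M(m^2) \ll_\epsilon Y^{1+\epsilon} (1 + \kappa Y)^2.
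\]
\end{lemma}

\begin{proof}
Let $\alpha$ be counted by $M(n)$ with $n \le Y^2$. Then $g^{-1} \alpha g \in n^{1/2} B_\kappa B_\kappa^{-1}$, so this matrix has diagonal entries $O(Y)$ and off-diagonal entries $O(\kappa Y)$. The element $\alpha$ is determined by
\[
u = \tr \alpha \in \Z \qquad \text{and} \qquad \beta = 2\alpha - u \in R.
\]
There are $O(Y)$ choices for $u$. The matrix $\beta$ lies in the three-dimensional space of traceless matrices, in a cylinder of length $O(Y)$ and radius $O(\kappa Y)$ about the line $\R\, g H g^{-1}$. This cylinder is covered by $O(Y(1+\kappa Y)^2)$ unit balls, each containing $O(1)$ points of $R$. There are therefore $O(Y(1+\kappa Y)^2)$ choices for $\beta$, which proves the first bound.

If $n = m^2$, then
\[
\det \beta = 4 \det \alpha - u^2 = (2m - u)(2m + u).
\]
When $\beta \neq 0$, the left side is a nonzero integer of size $O(Y^2)$, so the divisor bound leaves $O_\epsilon(Y^\epsilon)$ choices of $u$ for each $\beta$. The case $\beta = 0$ contributes $O(Y)$. This proves the second bound.
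\end{proof}

\begin{proof}[Proof of Proposition \ref{tube}]
Assume that $\|v\|_2 = 1$, and call the integral $\mu$. Let $f \in L^2(G)$ be equal to $v$ on $g B_\kappa$ and zero elsewhere, and put $F(h) = \sum_{\gamma \in \Gamma} f(\gamma h)$. Unfolding gives $\langle F, v \rangle = \mu$ and
\begin{equation}
\label{unfold}
|\langle T_n F, F \rangle| = n^{-1/2} \bigg| \sum_{\alpha \in R(n)} \int_G f(n^{-1/2} \alpha h) \overline{f(h)} \, dh \bigg| \le n^{-1/2} M(n) \mu,
\end{equation}
since at most $M(n)$ of the integrals are nonzero and each is at most $\mu$ by Cauchy--Schwarz.

Let $L \ge 2q$. For $j = 1,2$ define
\[
\Lambda_j = \sum_{L \le p \le 2L} |\lambda(p^j)|, \qquad \cT_j = \sum_{L \le p \le 2L} \pm T_{p^j},
\]
with the signs chosen so that $\cT_j v = \Lambda_j v$. Then
\begin{equation}
\label{CS}
\Lambda_j^2 \mu^2 = |\langle \cT_j F, v \rangle|^2 \le \langle \cT_j^2 F, F \rangle.
\end{equation}
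By (\ref{Heckerel}), the cross terms in $\cT_j^2$ are $\pm T_{(p_1 p_2)^j}$, and the diagonal terms are $T_p^2 = T_{p^2} + 1$ or $T_{p^2}^2 = T_{p^4} + T_{p^2} + 1$. We apply (\ref{unfold}) to each term in (\ref{CS}), and then Lemma \ref{count} with $Y = 1$, $2L$ and $4L^2$. This gives
\begin{align}
\label{amp1}
\Lambda_1^2 \mu & \ll L M(1) + \frac{1}{L} \sum_{n \le 4L^2} M(n) \ll L (1 + \kappa L)^2, \\
\notag
\Lambda_2^2 \mu & \ll L M(1) + \frac{1}{L} \sum_{n \le 4L^2} M(n) + \frac{1}{L^2} \sum_{m \le 4L^2} M(m^2) \\
\label{amp2}
& \ll_\epsilon L (1 + \kappa L)^2 + L^\epsilon (1 + \kappa L^2)^2.
\end{align}
Take $L = 2q \kappa^{-2/3}$, so that both (\ref{amp1}) and (\ref{amp2}) are $O_\epsilon(L^{1+\epsilon})$. The relation $\lambda(p)^2 = \lambda(p^2) + 1$ forces $|\lambda(p)| + |\lambda(p^2)| \ge 1/2$, so $\Lambda_1 + \Lambda_2 \gg L / \log L$ by Chebyshev's estimate. Hence $\mu \ll_\epsilon L^{-1+\epsilon} \log^2 L$, as required.
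\end{proof}

\section{Bounds for restriction norms}
\label{L2}

We first recall the usual weight basis of the representation generated by $\psi$. Put $r_n = (t^2 + (n+1/2)^2)^{1/2}$.

\begin{lemma}
\label{ladder}
There are orthonormal functions $\phi_n \in V$, $n \in \Z$, such that $\phi_0 = \psi$, $\phi_n(h k(\theta)) = e^{in\theta} \phi_n(h)$, and
\begin{equation}
\label{recur}
H \phi_n = \frac{i}{2} ( r_n \phi_{n+1} + r_{n-1} \phi_{n-1} ).
\end{equation}
\end{lemma}

\begin{proof}
Let $V_n \subset V$ be the subspace on which $W = in$ and $C = -(1/4+t^2)$. These subspaces are mutually orthogonal, and $\psi \in V_0$. The operators $E^\pm = H \pm iP$ satisfy
\[
[W, E^\pm] = \pm i E^\pm, \qquad E^\mp E^\pm = C + W^2 \pm iW, \qquad (E^+)^* = -E^-.
\]
Thus $E^+$ maps $V_n$ to $V_{n+1}$, $E^-$ maps $V_{n+1}$ to $V_n$, and both compositions equal $-r_n^2$. It follows that $E^+/(ir_n)$ and $E^-/(ir_n)$ are mutually inverse isometries between these spaces. Define $\phi_n \in V_n$ by transporting $\psi$ along them. Then (\ref{recur}) holds because $H = (E^+ + E^-)/2$.
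\end{proof}

Let $N = \lceil t^{1/2} \rceil \ge 2$. With this choice,
\begin{equation}
\label{rn}
r_n = t + O(1) \quad \text{for } |n| \le 3N.
\end{equation}
Fix a smooth function $b : \R \to [0,1]$ that is supported in $(-2,2)$ and equal to $1$ on $[-1,1]$, and write $b_n = b(n/N)$. We define the microlocal lift $\Psi \in V$, and a companion $\Psi_1 \in V$, by
\[
\Psi = N^{-1/2} \sum_n b_n \phi_n, \qquad \Psi_1 = (H - it) \Psi.
\]
By (\ref{recur}), the coefficient of $\phi_n$ in $\Psi_1$ is $\frac{i}{2} N^{-1/2} ( r_{n-1} b_{n-1} + r_n b_{n+1} - 2t b_n )$. This vanishes for $|n| > 2N$. For other $n$ it is $O(N^{-1/2})$, by (\ref{rn}) and the bound $b_{n-1} + b_{n+1} - 2b_n \ll N^{-2} \le t^{-1}$. Therefore
\begin{equation}
\label{norms}
\| \Psi \|_2 + \| \Psi_1 \|_2 \ll 1.
\end{equation}

For $g \in G$, let
\[
J(g) = \int_{-2}^2 \int_0^{2\pi} | \Psi( g a(x) k(\theta) ) |^2 \, d\theta \, dx.
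\]
Theorem \ref{main} is immediate from the next two propositions, both of which are uniform in $g$.

\begin{prop}
\label{lift}
We have $\int_0^1 |\psi(g a(x))|^2 dx \ll J(g)$.
\end{prop}

\begin{prop}
\label{flow}
We have $J(g) \ll_\epsilon t^{1/6 + \epsilon}$.
\end{prop}

\subsection{Passing to the microlocal lift}

To prove Proposition \ref{lift}, we show that the Gram matrix of the $\phi_n$ along the geodesic nearly solves the discrete wave equation, and apply d'Alembert's parallelogram rule. Put $f_n(x) = \phi_n(g a(x))$, let $A_n$ be the norm of $f_n$ in $L^2[-2,2]$, and define
\[
Q(j,m) = \int b(x) f_j(x) \overline{f_m(x)} \, dx, \qquad S = \frac{1}{N} \sum_{|n| \le N} A_n^2.
\]
Parseval's identity in $\theta$ gives $S \le J(g)$, so it suffices to show that $Q(0,0) \ll S$.

For $|n| < N$, equations (\ref{recur}) and (\ref{rn}) give
\[
f_n' = \frac{it}{2} ( f_{n+1} + f_{n-1} ) + O( |f_{n+1}| + |f_{n-1}| ).
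\]
We insert this in the identity $\int (b f_j \overline{f_m})' dx = 0$ and apply Cauchy--Schwarz to the error terms and to the term containing $b'$. Writing $A_n^* = A_{n-1} + A_n + A_{n+1}$, we obtain
\begin{equation}
\label{wave}
Q(j,m+1) - Q(j+1,m) - Q(j-1,m) + Q(j,m-1) \ll t^{-1} A_j^* A_m^*
\end{equation}
for $|j|, |m| < N$. If $(j,m) = (c-d, c+d+1)$ and $U(c,d) = Q(c-d,c+d)$, the left side of (\ref{wave}) is
\[
U(c+1,d+1) - U(c+1,d) - U(c,d+1) + U(c,d).
\]
Let $1 \le n \le N/2$, and sum over $0 \le c, d < n$. The pairs $(j,m)$ that occur are distinct and satisfy $|j|, |m| < N$. The sum telescopes, leaving
\[
Q(0,2n) - Q(n,n) - Q(-n,n) + Q(0,0) \ll t^{-1} \Big( \sum_{|j| \le N} A_j \Big)^2 \ll t^{-1} N^2 S \ll S.
\]
As $|Q(0,2n)| \le \frac12 Q(0,0) + \frac12 A_{2n}^2$ and $|Q(\pm n, n)| \le A_{\pm n} A_n$, we conclude that
\[
Q(0,0) \ll A_{2n}^2 + A_n^2 + A_{-n}^2 + S.
\]
Averaging over $1 \le n \le N/2$ gives $Q(0,0) \ll S$. \qed

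\subsection{Flowing into tubes}
\label{flowsec}

We turn to Proposition \ref{flow}, and begin by discarding small angles. For fixed $x$, the function $\theta \mapsto \Psi(g a(x) k(\theta))$ is a trigonometric polynomial with at most $4N$ terms. By Cauchy--Schwarz and Parseval,
\[
\sup_\theta |\Psi(g a(x) k(\theta))|^2 \le N \int_0^{2\pi} |\Psi(g a(x) k(\theta))|^2 d\theta.
\]
The set where $|\sin \theta| \le 1/(20N)$ has measure less than $1/(2N)$, so it accounts for at most half of $J(g)$. We divide the rest dyadically. Let
\[
\Theta_\kappa = \{ \theta \in [-\pi/2, \pi/2] : \kappa/2 < |\sin \theta| \le \kappa \}, \qquad
J_\kappa(g) = \int_{-2}^2 \int_{\Theta_\kappa} | \Psi( g a(x) k(\theta) ) |^2 \, d\theta \, dx.
\]
Since $a(x) k(\theta + \pi) = k(\pi) a(-x) k(\theta)$, we have
\begin{equation}
\label{dyadic}
J(g) \le 2 \sum_\kappa \big( J_\kappa(g) + J_\kappa(g k(\pi)) \big),
\end{equation}
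where $\kappa$ runs over those of $1, 1/2, 1/4, \ldots$ that exceed $1/(20N)$.

Applying the inequality $|w(0)|^2 \le 2 \int_0^1 (|w|^2 + |w'|^2) \, dy$ to $w(y) = e^{-ity} \Psi(g a(x) k(\theta) a(y))$ gives
\begin{equation}
\label{sobolev}
J_\kappa(g) \le \frac{4}{\kappa} \int_{-2}^2 \int_{\Theta_\kappa} \int_0^1 \big( |\Psi|^2 + |\Psi_1|^2 \big)( g a(x) k(\theta) a(y) ) \, |\sin \theta| \, dy \, d\theta \, dx.
\end{equation}
On this domain, the matrix
\[
h = a(x) k(\theta) a(y) = \begin{pmatrix} e^{(x+y)/2} \cos (\theta/2) & e^{(x-y)/2} \sin (\theta/2) \\ -e^{(y-x)/2} \sin (\theta/2) & e^{-(x+y)/2} \cos (\theta/2) \end{pmatrix}
\]
lies in $B_\kappa$, because $e^{3/2} < 5$ and $|\sin (\theta/2)| \le |\sin \theta| \le \kappa$. It also determines $(x,\theta,y)$: the product $h_{12} h_{21}$ and the sign of $h_{12}$ give $\theta \neq 0$, and then $h_{11}$ and $h_{12}$ give $x \pm y$. Finally, Haar measure is a constant multiple of
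\[
\frac{dh_{11} \, dh_{12} \, dh_{21}}{|h_{11}|} = \frac14 |\sin \theta| \, dx \, d\theta \, dy.
\]
Thus (\ref{sobolev}), Proposition \ref{tube} and (\ref{norms}) imply that
\begin{equation}
\label{Jkappa}
J_\kappa(g) \ll \kappa^{-1} \int_{g B_\kappa} \big( |\Psi|^2 + |\Psi_1|^2 \big) dh \ll_\epsilon \kappa^{-1/3 - \epsilon}
\end{equation}
for every $g \in G$. Substituting in (\ref{dyadic}) gives $J(g) \ll_\epsilon N^{1/3 + \epsilon} \ll t^{1/6 + \epsilon}$. This proves Proposition \ref{flow}, and with it Theorem \ref{main}. \qed

\section{The $L^4$ norm and the conditional bound}

\begin{proof}[Proof of Corollary \ref{L4}]
Blair and Sogge \cite[Theorem 1.1]{BS} prove that an $L^2$-normalised eigenfunction with eigenvalue $\delta^{-4}$ on a compact Riemannian surface satisfies
\[
\| \psi \|_4^4 \ll_\epsilon \delta^{-1-\epsilon} \sup_\ell \int_{\ell_\delta} |\psi|^2,
\]
where $\ell$ runs over unit geodesic segments and $\ell_\delta$ is the $\delta$-neighbourhood of $\ell$. We apply this on a fixed finite cover of $X$ without elliptic points, so that $\delta$ is comparable to $t^{-1/2}$. If a lift of $\ell$ to $\bH$ is moved by an isometry to the segment from $i$ to $ei$, its $\delta$-neighbourhood lies in a rectangle $|\operatorname{Re} z| \ll \delta$, $|\log \operatorname{Im} z| \le 2$. Applying Theorem \ref{main} on each vertical line of the rectangle gives $\int_{\ell_\delta} |\psi|^2 \ll_\epsilon \delta\, t^{1/6+\epsilon}$, and the corollary follows.
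\end{proof}

\begin{proof}[Proof of Theorem \ref{conditional}]
Hypothesis (\ref{thick}) says that $\Lambda_1 \gg_\epsilon L^{1-\epsilon}$. Taking $L = 2q/\kappa$ in (\ref{amp1}) therefore improves the exponent in Proposition \ref{tube} from $2/3$ to $1$. The bound (\ref{Jkappa}) becomes $J_\kappa(g) \ll_\epsilon \kappa^{-\epsilon}$, and we conclude by (\ref{dyadic}) and Proposition \ref{lift}.
\end{proof}

\end{document}
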